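\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{other}{Theorem}
\renewcommand{\theother}{\Alph{other}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{{\mathbb B_N}}
\newcommand{\sn}{{\mathbb S_N}}
\newcommand{\cn}{\mathbb C^N}
\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Peak sets, polynomial hulls and Besov-Lipschitz curves]
{Peak sets, polynomial hulls and Besov-Lipschitz curves on the unit sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the peak sets of the ball algebra among all compact sets of $\sigma$-finite nonisotropic length. The only obstructions are transverse arcs which are sums of a holomorphic Dirichlet function and a mean Besov-Lipschitz function of order $1/2$. Henkin measures on sets of $\sigma$-finite length are characterized by these arcs, by the tangential gradient of a Cauchy transform, and by the existence of radial limits of bounded holomorphic functions. We also prove that the polynomial hull of a compact subset of the sphere of finite nonisotropic length adds to it at most an analytic curve of finite area.
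\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $N\ge2$, $\bn$ is the open unit ball of $\cn$, $\sn$ is its boundary, and $A(\bn)$ is the algebra of functions continuous on $\overline\bn$ and holomorphic in $\bn$. Put
\[
d(z,w)=|1-\ip zw|,\qquad Q(\zeta,r)=\{\eta\in\sn: d(\zeta,\eta)<r\}.
\]
The function $d^{1/2}$ satisfies the triangle inequality on $\overline\bn$, and $|z-w|^2\le2\Re(1-\ip zw)$, with equality on $\sn$. The (nonisotropic) \emph{length} of $E\subset\sn$ is
\[
\ell(E)=\lim_{\eps\to0}\ \inf\Big\{\sum r_j: E\subset\bigcup Q(\zeta_j,r_j),\ \zeta_j\in\sn,\ r_j<\eps\Big\}.
\]
Sets of finite Euclidean length have finite length in this sense.

A compact set $X\subset\sn$ is a \emph{peak set} if some $g\in A(\bn)$ equals $1$ on $X$ and satisfies $|g|<1$ on $\overline\bn\setminus X$. A \emph{representing measure} is a probability measure $\rho$ on $\sn$ with $\int f\,d\rho=f(0)$ for $f\in A(\bn)$. A measure is a \emph{Henkin measure} if it is absolutely continuous with respect to some representing measure. We need the following classical facts \cite[Theorems 10.1.2 and 9.4.4]{Ru}.

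\begin{other}\label{A}
A compact set $X\subset\sn$ is a peak set if and only if $\rho(X)=0$ for every representing measure $\rho$. The same sets are the zero sets, and the interpolation sets, of $A(\bn)$ in $\sn$. Every measure on $\sn$ is the sum of a Henkin measure and a measure carried by a countable union of peak sets.
\end{other}

In the disc this says that the peak sets are the closed sets of measure zero. In the ball there are many representing measures, and it is an old problem to describe peak sets geometrically. By the work of Davie and {\O}ksendal \cite{DO}, compact sets of zero length are peak sets. For sets of positive finite length, size no longer decides. The circle $\{(e^{it},0,\dots,0)\}$ is not a peak set, whereas for $N\ge3$ the real two-sphere $\sn\cap(\R^3\times\{0\})$ is one. We solve the problem for all sets of $\sigma$-finite length. Our starting point is the description of Besov-Lipschitz spaces, by differences and by tangential derivatives, given by Jevti\'c and Pavlovi\'c \cite{JP}.

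\emph{Convention}. Measures on $\sn$, other than $\ell$, are finite positive Borel measures. The Lebesgue measure of $K\subset\R$ is $|K|$. The letters $c,C$ denote positive constants, which may depend on the curve and the measure under consideration, and $a\asymp b$ means $cb\le a\le Cb$.

\subsection{Peak sets and Besov arcs}
For a $2\pi$-periodic function $u:\R\to\cn$ let $\Delta_tu(x)=u(x+t)-u(x)$. The mean Besov-Lipschitz space $\Lip^{p,p}_{1/2}$ consists of those $u\in L^p(0,2\pi)$ for which
\[
\int_0^1\left[\frac{\|\Delta_tu\|_p}{t^{1/2}}\right]^p\frac{dt}t<\infty .
\]
The members of $\Lip^{2,2}_{1/2}$ whose negative Fourier coefficients vanish form the Dirichlet space $\Lambda^{2,2}_{1/2}$.

A \emph{transverse arc} is a map $\gamma:K\to\sn$, where $K\subset\R$ is compact, $|K|>0$ and $\operatorname{diam}K\le1$, such that
\begin{equation}\label{T}
c(s-x)\le\Im\ip{\gamma(s)}{\gamma(x)}\le d(\gamma(s),\gamma(x))\le C(s-x),\quad x,s\in K,\ x<s.
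\end{equation}
The set $K$ may be totally disconnected. Note that $\ell(\gamma(Z))\asymp|Z|$ for Borel sets $Z\subset K$. We call $\gamma$, and also its image, a \emph{Besov arc} if in addition
\begin{equation}\label{B}
\gamma=a+u\ \text{ a.e. on }K,\quad\text{for some } a\in\Lambda^{2,2}_{1/2},\ u\in\Lip^{1,1}_{1/2}.
\end{equation}

\begin{thm}\label{sets}
A compact set $X\subset\sn$ of $\sigma$-finite length is a peak set if and only if it contains no Besov arc.
\end{thm}

There is also a test which requires no search for arcs. Let
\[
\mathcal C\mu(z)=\int_{\sn}\frac{d\mu(\eta)}{1-\ip z\eta},\qquad
\nabla_Tf=\sum_{i<j}\Big|\bar z_i\frac{\partial f}{\partial z_j}-\bar z_j\frac{\partial f}{\partial z_i}\Big|,
\]
and, for $\zeta\in\sn$,
\[
P\mu(\zeta)=\sup_{0<r<1}\Re\mathcal C\mu(r\zeta),\qquad
V\mu(\zeta)=\int_0^1\nabla_T\mathcal C\mu(r\zeta)\,\frac{dr}{(1-r)^{1/2}} .
\]
Our main result is the following.

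\begin{thm}\label{main}
Let $\mu$ be carried by a Borel set of $\sigma$-finite length. Then these four conditions are equivalent:
\begin{itemize}
\item[$(H)$] $\mu$ is a Henkin measure;
\item[$(\mathcal C)$] $P\mu+V\mu<\infty$ $\mu$-almost everywhere;
\item[$(B)$] $\mu\ll\ell$, and $\mu$ is carried by countably many Besov arcs;
\item[$(F)$] every $f\in H^\infty(\bn)$ has a radial limit $\mu$-almost everywhere.
\end{itemize}
Whether or not they hold, the Henkin part of $\mu$ in Theorem \ref{A} is the restriction of $\mu$ to the set $\{P\mu+V\mu<\infty\}$.
\end{thm}

Thus a compact set $X$ of finite length is a peak set if and only if $P\mu+V\mu=\infty$ $\mu$-a.e.\ for the single measure $\mu=\ell|_X$.

For smooth sets the answer has long been known. Compact subsets of complex-tangential $C^1$ manifolds are peak sets; this is due to Rudin \cite{Ru1}, after work of Henkin, Nagel, and Burns and Stout. Smooth transverse curves are not peak sets. Nagel \cite{Na} proved this by means of Cauchy transforms, and Nagel and Rudin \cite{NR} proved $(F)$ for arc length on such curves; see also Nagel and Wainger \cite{NW}. Rudin \cite{Ru} asked whether $(F)$ holds for every representing measure. Theorem \ref{main} shows that it does on every set of $\sigma$-finite length. Theorem \ref{sets} is analogous to David's theorem \cite{Da} on removable plane sets of finite length, with Besov arcs in the role of rectifiable curves.

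The next two corollaries identify $1/2$ as the exact exponent down to which the classical theory of curves survives.

\begin{cor}\label{young}
Let $\gamma:[0,1]\to\sn$ be continuous and of finite $p$-variation for some $p<2$; for example, let $\gamma$ be H\"older continuous of order greater than $1/2$. Then $\gamma([0,1])$ is a peak set if and only if the Stieltjes integral $\int_0^t\ip{d\gamma}{\gamma}$ vanishes for all $t$.
\end{cor}

\begin{cor}\label{lac}
Let $n$ be a sufficiently large integer, let $c_k$ be real numbers with $\sum c_k^2<\infty$, and put
\[
\varphi(t)=\sum_{k\ge1}c_kn^{-k/2}\cos n^kt,\qquad
\gamma(t)=e^{it}(\cos\varphi(t),\sin\varphi(t),0,\dots,0).
\]
Then $\gamma$ is H\"older continuous of order $1/2$, and $\ip{\gamma(s)}{\gamma(x)}=1+i(s-x)+o(|s-x|)$ uniformly. The curve $\gamma(\R)$ is a peak set if and only if $\sum|c_k|=\infty$.
\end{cor}

In particular, a curve which is transverse at every point can be a peak set.

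\subsection{Polynomial hulls}
The polynomial hull $\widehat X$ of $X$ is the set of $z\in\cn$ such that $|p(z)|\le\max_X|p|$ for every polynomial $p$.

\begin{thm}\label{hull}
If $X\subset\sn$ is compact and $\ell(X)<\infty$, then $\widehat X\setminus X$ is empty or is an analytic subset of $\bn$ of pure dimension one. Its area is at most $2\pi\ell(X)$.
\end{thm}

Results of this kind begin with Wermer's theorem on real-analytic curves \cite{We}. The closest one is due to Dinh and Lawrence \cite{DL}, who treat compact sets of finite \emph{Euclidean} length in strictly convex boundaries. The sets in Theorem \ref{hull} may have Euclidean dimension two. The proof, in Section 6, is independent of the other sections.

\subsection{Reduction to curves}
For a map $\Gamma:\R\to\overline\bn$ write
\[
H(x,s)=\ip{\Gamma(s)-\Gamma(x)}{\Gamma(x)}.
\]
We call $(\Gamma,K)$ a \emph{Dirichlet curve} if $\Gamma\in\Lip^{2,2}_{1/2}$, $\Gamma|_K$ is a transverse arc, and, for some bounded open interval $J\supset K$,
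\begin{align}
|H(x,s)|&\le C|s-x|,\qquad x,s\in\R,\label{L}\\
\frac{\Im H(x,s)}{s-x}&\ge c,\qquad x\in K,\ s\in J\setminus\{x\}.\label{J}
\end{align}
For a periodic locally integrable $v$ put
\[
\mathcal Dv(x+iy)=\int_\R\frac{v(s)\,ds}{(s-x+iy)^2},\qquad
Wv(x)=\int_0^1|\mathcal Dv(x+iy)|\,\frac{dy}{y^{1/2}} .
\]
The operator $\mathcal D$ annihilates $e^{iks}$ for $k\ge0$, so $W$ measures only the antiholomorphic part of $v$. Theorem \ref{main} rests on three theorems, proved in Sections 2, 3 and 4 respectively.

\begin{thm}\label{struct}
Let $\mu$ be carried by a set of $\sigma$-finite length, and let $P\mu<\infty$ $\mu$-a.e. Then $\mu\ll\ell$, and there are countably many Dirichlet curves $(\Gamma_n,K_n)$ such that $\mu$ is carried by $\bigcup\Gamma_n(K_n)$ and $\ell\ll\mu$ on each $\Gamma_n(K_n)$.
\end{thm}

\begin{thm}\label{comp}
Let $(\Gamma,K)$ be a Dirichlet curve and $\nu$ any measure on $\sn$. For a.e.\ $x\in K$ we have $P\nu(\Gamma(x))<\infty$, and
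\[
W\Gamma(x)<\infty\implies V\nu(\Gamma(x))<\infty .
\]
If $\ell\ll\nu$ on $\Gamma(K)$, the reverse implication also holds for a.e.\ $x\in K$.
\end{thm}

\begin{thm}\label{fatou}
{\rm(a)} Let $(\Gamma,K)$ be a Dirichlet curve with $W\Gamma<\infty$ a.e.\ on $K$. Then $\Gamma(K)$ is, up to zero length, a countable union of Besov arcs, and every $f\in H^\infty(\bn)$ has a radial limit at $\Gamma(x)$ for a.e.\ $x\in K$.

{\rm(b)} Every Besov arc is covered, up to zero length, by countably many sets $\Gamma(K)$ as in {\rm(a)}.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{sets}]
Theorem \ref{fatou} gives $(B)\Rightarrow(F)$. If $g$ peaks on $X$, the bounded function $\exp(i\log(1-g))$ has no radial limit at any point of $X$. So $(F)$ implies that $\mu$ vanishes on peak sets, and Theorem \ref{A} gives $(H)$.

Let $G=\{P\mu+V\mu<\infty\}$. The kernel of $\mathcal C$ has positive real part, so Theorem \ref{struct} applies to $\mu|_G$. On the resulting curves $W\Gamma_n<\infty$ a.e., by Theorem \ref{comp} with $\nu=\mu$. By Theorem \ref{fatou}(a), $\mu|_G$ satisfies $(B)$, and hence is a Henkin measure. In particular $(\mathcal C)\Rightarrow(B)$.

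Now let $\mu_a$ be the Henkin part of $\mu$. Then $\mu_a\ll\rho|_E$, where $\rho$ is a representing measure and $E$ has $\sigma$-finite length. Since $\mathcal C\rho\equiv1$, we have $P\rho=1$ and $V\rho=0$. Apply Theorem \ref{struct} to $\rho|_E$. Theorem \ref{comp} with $\nu=\rho$ gives $W\Gamma_n<\infty$ a.e.\ on $K_n$. The same theorem with $\nu=\mu$ then shows that $\ell$-almost every point of $\Gamma_n(K_n)$ is in $G$. So $\mu_a$ is carried by $G$. This proves $\mu_a=\mu|_G$ and $(H)\Rightarrow(\mathcal C)$.

Finally, length on a Besov arc is a nonzero Henkin measure, so no peak set contains a Besov arc. If $X$ has $\sigma$-finite length and is not a peak set, then $\rho|_X\ne0$ for some representing measure $\rho$. By $(B)$, $X$ meets a Besov arc in positive length, and the intersection is a Besov arc.
\end{proof}

\section{Measures of finite energy and Dirichlet curves}

Let $\Theta\mu(\zeta)=\limsup_{r\to0}\mu(Q(\zeta,r))/r$. The density theorems \cite[2.10.19]{Fe}, in the metric $d^{1/2}$, say that for Borel sets $E$ and $t>0$,
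\begin{equation}\label{dens}
\begin{aligned}
\Theta\mu\le t\text{ on }E&\implies\mu(E)\le Ct\,\ell(E),\\
\Theta\mu\ge t\text{ on }E&\implies t\,\ell(E)\le C\mu(E).
\end{aligned}
\end{equation}
Consequently $\Theta\mu<\infty$ $\ell$-a.e., and $\mu(Q(\zeta,r)\setminus E)=o(r)$ for $\ell$-a.e.\ $\zeta\in E$. Also $\Theta\mu>0$ $\mu$-a.e.\ on any set of $\sigma$-finite length.

With $r=1/(1+h)$ and $w=1-\ip\zeta\eta$ we have
\begin{equation}\label{re}
r\Re\mathcal C\mu(r\zeta)=\int\frac{h+\Re w}{|h+w|^2}\,d\mu
=\int\frac{h\,d\mu}{h^2+|w|^2}+\int\frac{\Re w}{|h+w|^2}\,\frac{|w|^2-h^2}{|w|^2+h^2}\,d\mu .
\end{equation}
Put
\[
U\mu(\zeta)=\int_{\eta\ne\zeta}\frac{|\zeta-\eta|^2}{d(\zeta,\eta)^2}\,d\mu(\eta).
\]
By \eqref{re} and Fatou's lemma, $U\mu\le2P\mu$, and
\begin{equation}\label{PU}
P\mu(\zeta)<\infty\iff\Theta\mu(\zeta)+U\mu(\zeta)<\infty .
\end{equation}
We use the following case of a theorem of Chalmoukis and Hartz on the Drury--Arveson space \cite[Theorem 1.1 and Section 2]{CH}.

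\begin{other}\label{CHthm}
If $\sup_{r<1}\int\Re\mathcal C\mu(r\zeta)\,d\mu(\zeta)<\infty$, then $\mathcal C\mu$ has a finite radial limit $\mu$-almost everywhere.
\end{other}

The function $H$ satisfies two identities:
\begin{gather}
H(x,s)+H(s,x)=-|\Gamma(s)-\Gamma(x)|^2,\label{sym}\\
H(x,s')=H(x,s)+H(s,s')-\ip{\Gamma(s')-\Gamma(s)}{\Gamma(s)-\Gamma(x)}.\label{coc}
\end{gather}
By the first, a Dirichlet curve is H\"older continuous of order $1/2$.

\begin{lem}\label{ext}
Let $\gamma:K\to\sn$ be a transverse arc with
\begin{equation}\label{en}
\int_K\int_K\frac{|\gamma(s)-\gamma(x)|^2}{(s-x)^2}\,ds\,dx<\infty .
\end{equation}
Then there are Dirichlet curves $(\Gamma,K')$ with $K'\subset K$, $\Gamma=\gamma$ on $K'$, and $|K\setminus K'|$ arbitrarily small.
\end{lem}

\begin{proof}
Extend $\gamma$ periodically to $\tilde K=K+2\pi\mathbb Z$. Choose a compact $K_1\subset K$ of nearly full measure and a number $M$ such that
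\[
\int_{\tilde K}\frac{|\gamma(t)-\gamma(x)|^2}{(t-x)^2}\,dt\le M,\quad
|K\cap[x-r,x+r]|\ge\frac rM\qquad(x\in K_1,\ 0<r\le\pi).
\]
Let $\Gamma$ equal $\gamma$ on $\tilde K_1=K_1+2\pi\mathbb Z$ and be affine on the closure $[p,q]$ of each complementary interval. It is H\"older continuous of order $1/2$. For $x,s\in[p,q]$,
\[
|H(x,s)|\le\frac{|s-x|}{q-p}\big(|H(p,q)|+|\Gamma(q)-\Gamma(p)|^2\big)\le C|s-x| .
\]
Together with \eqref{T}, \eqref{sym} and \eqref{coc}, this gives \eqref{L}. Let $J=(\min K_1,\max K_1)$, and let $K'\subset K_1\cap J$ be compact and of nearly full measure. Then \eqref{J} follows from \eqref{T}, since $H(x,\cdot)$ is affine on each $[p,q]$.

It remains to show that $\Gamma\in\Lip^{2,2}_{1/2}$. Let $\delta(s)=\dist(s,\tilde K_1)$. By symmetry it suffices to bound
\[
\int_{\delta(s')\le\delta(s)}\frac{|\Gamma(s')-\Gamma(s)|^2}{(s'-s)^2}\,ds'
\]
uniformly in $s$. We may assume $\delta=\delta(s)>0$. For $|s'-s|\le\delta$ we have $|\Gamma(s')-\Gamma(s)|\le C|s'-s|\delta^{-1/2}$. This and the H\"older condition take care of $|s'-s|\le8\delta$. For the other $s'$, let $x\in\tilde K_1$ be nearest to $s$. The set of $t\in\tilde K$ with $|t-s'|\le2\delta$ has measure at least $\delta/M$, and for such $t$,
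\[
|\Gamma(s')-\Gamma(s)|^2\le C\delta+C|\gamma(t)-\gamma(x)|^2,\qquad|t-x|\le2|s'-s| .
\]
Averaging in $t$ and integrating in $s'$ gives the bound $C+CM^2$.
\end{proof}

In the next proof, the ordering of a nearly vertical set is a device familiar from the Heisenberg group; see \cite{Ko,AY}.

\begin{proof}[Proof of Theorem \ref{struct}]
By \eqref{PU} and \eqref{dens}, $\mu\ll\ell$. By exhaustion, it suffices to find, when $\mu\ne0$, one Dirichlet curve with $\ell\ll\mu$ on $\Gamma(K)$. After restricting $\mu$ and multiplying it by a constant, we may assume that $\mu(\sn)\le1$ and that $P\mu$ is bounded on its support.

By Theorem \ref{CHthm}, the left side of \eqref{re} converges $\mu$-a.e.\ as $h\to0$. The last integral in \eqref{re} converges by dominated convergence. Hence $\int h(h^2+d(\zeta,\eta)^2)^{-1}d\mu(\eta)$ converges. By Loomis' theorem \cite{Lo}, a positive measure on $\R$ whose Poisson integral has a finite vertical limit at $0$ has a symmetric derivative there. Applied to the image of $\mu$ under $d(\zeta,\cdot)$, it shows that $\lim_{r\to0}\mu(Q(\zeta,r))/r$ exists $\mu$-a.e. The limit is positive and finite $\mu$-a.e.

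Let $\eps=1/100$. By Egorov's theorem there are $\theta,r_0>0$ and a compact set $E$ with $\mu(E)>0$ such that
\begin{equation}\label{unif}
|\mu(Q(\zeta,r))-2\theta r|\le\eps\theta r,\qquad\zeta\in E,\ r\le r_0,
\end{equation}
and such that the contribution of $Q(\zeta,r)$ to $U\mu(\zeta)$ tends to $0$ with $r$, uniformly on $E$. Let $\zeta\ne\xi$ be close points of $E$, and put $r=d(\zeta,\xi)$, $s=|\zeta-\xi|^2/8\le r/4$. Every $\eta\in Q(\xi,s)$ satisfies $|\eta-\zeta|^2\ge2s$ and $d(\eta,\zeta)<3r$. So $Q(\zeta,3r)$ contributes at least $2\theta s^2/(9r^2)$ to $U\mu(\zeta)$. Thus $s/r\to0$ uniformly as $r\to0$. Replacing $E$ by a small piece of it, we may assume that
\[
|\zeta-\xi|^2\le\eps\,d(\zeta,\xi),\qquad d(\zeta,\xi)<r_0/10,\qquad\zeta,\xi\in E .
\]

Put $\tau(\zeta,\xi)=\Im\ip\xi\zeta$. On $E$ we have $|\tau|\le d\le(1+\eps)|\tau|$, and
\begin{equation}\label{add}
|\tau(\zeta,\eta)-\tau(\zeta,\xi)-\tau(\xi,\eta)|=|\Im\ip{\eta-\xi}{\zeta-\xi}|
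\le\eps\big(|\tau(\zeta,\xi)|+|\tau(\xi,\eta)|\big).
\end{equation}
Hence the relation $\zeta\prec\xi$, defined by $\tau(\zeta,\xi)>0$, is a linear order on $E$.

We claim that the mass near a point cannot all lie on one side of it. For $\zeta\in E$ and $r\le r_0$ let $L=\{\eta\in E:-r\le\tau(\zeta,\eta)\le0\}$. By \eqref{add},
\[
d(\xi,\eta)<|\tau(\zeta,\xi)-\tau(\zeta,\eta)|+4\eps r,\qquad\xi,\eta\in L .
\]
If $\tau(\zeta,\xi)\in[-3r/4,-r/4]$ for some $\xi\in L$, then $L\subset Q(\xi,0.79r)$. Otherwise $L$ is covered by two balls of radius $0.29r$ with centers in $E$. In both cases \eqref{unif} gives $\mu(L)\le1.6\,\theta r$.

Choose $r_1>0$ and a compact $E'\subset E$, of positive measure and of $d$-diameter less than $r_1$, such that $\mu(E\cap Q(\zeta,r))\ge1.9\,\theta r$ for $\zeta\in E'$, $r\le r_1$. Let $\zeta\prec\xi$ be in $E'$ and take $r=\tau(\zeta,\xi)/2$. By \eqref{add},
\[
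(E\cap Q(\zeta,r))\setminus L\subset\{\eta\in E:\zeta\prec\eta\prec\xi\}\subset Q(\zeta,2d(\zeta,\xi)),
\]
and the first set has measure at least $0.3\,\theta r$. Since $\mu$ has no atoms, the function $t(\zeta)=\mu\{\eta\in E:\eta\prec\zeta\}$ satisfies $t(\xi)-t(\zeta)\asymp\tau(\zeta,\xi)\asymp d(\zeta,\xi)$. So the inverse of $t|_{E'}$ is a transverse arc. By \eqref{dens}, $\ell\le C\mu$ on $E'$, and \eqref{en} follows because $U\mu$ is bounded there. Now apply Lemma \ref{ext}.
\end{proof}

\section{Tangential derivatives of Cauchy transforms}

Fix a Dirichlet curve $(\Gamma,K)$ and put $p_k(t)=2^{-k/2}(2^{-k}+|t|)^{-3/2}$, $k\ge0$; then $\int p_k=4$. The following lemma is a nonisotropic version of Dorronsoro's theorem on affine approximation \cite{Do}.

\begin{lem}\label{dor}
There are measurable real functions $\tau_k$ on $K$ such that the numbers $\eps_k(x)\ge0$ defined by
\[
\eps_k(x)^2=\int_\R\left(\frac{|\Delta_t\Gamma(x)|^2}{2^{-k}+|t|}
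+\frac{|H(x,x+t)-i\tau_k(x)t|^2}{(2^{-k}+|t|)^2}\right)p_k(t)\,dt
\]
satisfy $\sum_k\int_K\eps_k^2\,dx<\infty$. Moreover $c\le\tau_k\le C$ for large $k$, and $\tau_{k+1}-\tau_k\to0$ a.e.
\end{lem}

\begin{proof}
Norms are taken over a period. The functions $q_t(x)=H(x,x+t)/t$ are uniformly bounded. Put $\psi(t)=\|\Delta_t\Gamma\|_2^2/t$, so that $\int_0^\infty\psi(t)\,dt/t<\infty$. For $t>0$ and $0<\theta<1$, \eqref{coc} gives
\[
q_t+e=\theta q_{\theta t}+(1-\theta)\tilde q,\qquad\tilde q=q_{(1-\theta)t}(\cdot+\theta t),
\]
where $|e|\le C$ and $\|e\|_1\le\psi(\theta t)+\psi((1-\theta)t)$. Therefore
\[
\theta(1-\theta)\|q_{\theta t}-\tilde q\|_2^2\le\theta\|q_{\theta t}\|_2^2+(1-\theta)\|q_{(1-\theta)t}\|_2^2-\|q_t\|_2^2+C\|e\|_1 .
\]
Integrate against $dt/t$ over $(\eta,2)$. A change of variable shows that the first three terms on the right contribute at most $C\theta\log\frac1\theta+C(1-\theta)\log\frac1{1-\theta}$, for every $\eta>0$. So
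\[
\theta(1-\theta)\int_0^2\|q_{\theta t}-\tilde q\|_2^2\,\frac{dt}t\le C .
\]
Now $q_{\theta t}-q_t=(1-\theta)(q_{\theta t}-\tilde q)+e$. Also $q_{-t}(x+t)=q_t(x)+|\Delta_t\Gamma(x)|^2/t$ by \eqref{sym}, so the case $\theta=1/2$ gives $\int_0^1\|q_{-t}-q_t\|_2^2\,dt/t<\infty$. It follows that
\begin{equation}\label{qq}
\int_{-1}^1\|q_{\theta t}-q_t\|_2^2\,\frac{dt}{|t|}\le C,\qquad\frac14\le|\theta|\le1 .
\end{equation}

Let $\omega_k(x)^2$ be the mean of $|q_s(x)-q_t(x)|^2$ over $2^{-k-2}\le|s|,|t|\le2^{-k}$. By \eqref{qq}, $\sum\|\omega_k\|_2^2<\infty$. Let $m_k(x)$ be the mean of $q_t(x)$ over $A_k=\{2^{-k-1}\le|t|\le2^{-k}\}$, and let $\tau_k=\Im m_k$. Then $|m_{k+1}-m_k|\le C\omega_k$, and the bounds on $\tau_k$ follow from \eqref{L} and \eqref{J}. For $x\in K$ we have $\Re H(x,s)\le0$. So $\Re q_t(x)$ has opposite signs on the two halves of $A_k$, and $|\Re m_k|\le C\omega_k$. Thus, on $K$,
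\[
\int_{A_j}|q_t-i\tau_k|^2p_k(t)\,dt\le C2^{-|j-k|/2}\Big(\sum_{l=\min(j,k)}^{\max(j,k)}\omega_l\Big)^2,\qquad j\ge0 .
\]
The sum of the right sides over $j$ and $k$ is at most $C\sum\omega_l^2$. The range $|t|>1$ contributes $O(2^{-k/2})$. For the first term in $\eps_k^2$, use $\sum_kp_k(t)/(2^{-k}+|t|)\le Ct^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
It suffices to work on a compact set $K_1\subset K$ on which
\[
\nu(Q(\Gamma(x),r))\le Cr\quad(r>0),\qquad\int_\R|\Delta_t\Gamma(x)|^2\,\frac{dt}{t^2}\le C,
\]
since such sets exhaust $K$ up to measure zero. For $\eta\in\sn$ let $\delta(\eta)=\min_{x\in K_1}d(\eta,\Gamma(x))$, and let $\pi(\eta)$ be the least $x$ at which the minimum is attained. The triangle inequality gives
\begin{equation}\label{proj}
d(\eta,\Gamma(x))\asymp\delta(\eta)+|x-\pi(\eta)|,\qquad x\in K_1 .
\end{equation}
Since $|\Gamma(x)-\eta|^2\le2|\Gamma(x)-\Gamma(\pi(\eta))|^2+4\delta(\eta)$, we obtain
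\[
\int_{K_1}\frac{|\Gamma(x)-\eta|^2}{d(\Gamma(x),\eta)^2}\,dx\le C,\qquad\eta\in\sn .
\]
By Fubini's theorem and \eqref{PU}, $P\nu(\Gamma(x))<\infty$ a.e.\ on $K_1$.

For $x\in K_1$, $\zeta=\Gamma(x)$ and $0<h\le1$ define
\[
\phi(z)=\phi_{x,h}(z)=\frac{h^{1/2}(z-\zeta)}{(h+1-\ip z\zeta)^2},\qquad z\in\overline\bn .
\]
If $r=1/(1+h)$, then $h^{1/2}\nabla_T\mathcal C\nu(r\zeta)$ is comparable to the norm of the component of $\int\phi\,d\nu$ orthogonal to $\zeta$. The component along $\zeta$ is $O(h^{1/2}\log(2/h))$. Hence
\begin{equation}\label{Vphi}
V\nu(\zeta)<\infty\iff\int_0^1\Big|\int\phi_{x,h}\,d\nu\Big|\,\frac{dh}h<\infty .
\end{equation}

For a half-open dyadic interval $I$, with halves $I_\pm$, put
\[
\widehat I=\{\eta:\pi(\eta)\in I,\ \delta(\eta)\le|I|\},\quad
T_I=\widehat I\setminus(\widehat I_+\cup\widehat I_-),\quad g_I=\frac{\nu(\widehat I)}{|I|}\le C .
\]
Let $g_k=\sum_{|I|=2^{-k}}g_I1_I$. Only intervals which meet $K_1$ will matter. We take $k\ge k_0$, with $k_0$ so large that these intervals lie in $J$ and that $\tau_k\ge c$. We shall prove that, for $2^{-k-2}\le h\le2^{-k}$,
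\begin{equation}\label{key}
\Big|\int\phi_{x,h}\,d\nu+\frac{g_k(x)}{\tau_k(x)^2}\,h^{1/2}\,\mathcal D\Gamma\Big(x+\frac{ih}{\tau_k(x)}\Big)\Big|\le R_k(x),
\qquad\sum_k\int_{K_1}R_k\,dx<\infty .
\end{equation}
This will finish the proof. Indeed, for a.e.\ $x$ the intervals $[2^{-k-2}/\tau_k,2^{-k}/\tau_k]$ cover some $(0,y_0)$ with bounded overlap, and the $g_k$ are bounded. If $\ell\ll\nu$ on $\Gamma(K)$, then $\liminf g_k>0$ a.e.\ on $K_1$ by Lebesgue's differentiation theorem. So both implications follow from \eqref{Vphi} and \eqref{key}. We call an error \emph{summable} if it has a majorant $R_k$ as in \eqref{key}.

\emph{Step 1: square sums.} Put $\sigma_I=|g_{I_+}-g_{I_-}|$ and $\sigma_j=\sum_{|I|=2^{-j}}\sigma_I1_I$. Since $g_I=\frac12(g_{I_+}+g_{I_-})+\nu(T_I)/|I|$,
\[
\tfrac14|I|\sigma_I^2\le|I_+|g_{I_+}^2+|I_-|g_{I_-}^2-|I|g_I^2+C\nu(T_I).
\]
The sets $T_I$ are disjoint and the other terms telescope. Hence
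\begin{equation}\label{mart}
\sum_j\|\sigma_j\|_2^2<\infty,\qquad\sum_j\|g_{j+1}-g_j\|_2^2<\infty .
\end{equation}
Let $\alpha_k(x)^2=\int|\Delta_tg_k(x)|^2p_k(t)\,dt$. A function $v$ which is constant on dyadic intervals of length $2^{-j}$ satisfies $\|\Delta_tv\|_2^2\le C\min(1,2^j|t|)\|v\|_2^2$. Therefore
\[
\|\alpha_k\|_2\le C2^{-k/4}+C\sum_{k_0\le j<k}2^{(j-k)/4}\|g_{j+1}-g_j\|_2,
\]
and $\sum\|\alpha_k\|_2^2<\infty$. Finally, let $|I|^{1/2}\beta_I$ be the mean of $|\Gamma(s)-\Gamma(s')|$ over $I_-\times I_+$. These squares are disjoint and $\Gamma\in\Lip^{2,2}_{1/2}$, so $\sum_{I\subset J}|I|\beta_I^2<\infty$.

\emph{Step 2: replacing $\nu$ by $g_k\,ds$.} By \eqref{proj}, $|\phi|\le C2^{-k/2}(\delta+|x-\pi|)^{-3/2}$ on $\sn$. The integral of this bound in $x$ is at most $C(2^k\delta)^{-1/2}$. Summing over those $k$ for which $2^k\delta>1$, we see that $\int_{\delta>2^{-k}}\phi\,d\nu$ is summable.

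Let $\phi_I$ be the mean of $\phi\circ\Gamma$ over $I$, and put
\[
Y_j=\int_{\delta\le2^{-j}}\phi\,d\nu-\int_Jg_j\,\phi\circ\Gamma\,ds .
\]
By uniform continuity, $Y_j\to0$. Summing the differences $Y_j-Y_{j+1}$ gives
\begin{equation}\label{Y}
Y_k=\sum_{|I|\le2^{-k}}\Big[\frac{|I|}4(g_{I_+}-g_{I_-})(\phi_{I_+}-\phi_{I_-})+\int_{T_I}(\phi-\phi_I)\,d\nu\Big].
\end{equation}
Let $I$ meet $K_1$, $|I|\le2^{-k}$, and $L=2^{-k}+\dist(x,I)$. For $z,w\in\widehat I\cup\Gamma(I)$, relations \eqref{L}, \eqref{J} and \eqref{proj} give
\[
|h+1-\ip z\zeta|\asymp L,\qquad|z-\zeta|^2\le CL,\qquad|z-w|^2+|\ip{z-w}w|\le C|I| .
\]
Since $|\ip{z-w}\zeta|\le C|I|+|z-w||w-\zeta|$, it follows that
\[
|\phi(z)-\phi(w)|\le C2^{-k/2}\Big(\frac{|z-w|}{L^2}+\frac{|I||w-\zeta|}{L^3}\Big)\le C2^{-k/2}\frac{|I|^{1/2}}{L^2}.
\]
Use the first bound for the first term in \eqref{Y}, and the second bound for the second term. With the Cauchy--Schwarz inequality this gives
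\[
|Y_k|\le C2^{-k/2}\sum_{|I|\le2^{-k}}\frac{|I|^{1/2}}{L^2}\big(|I|\sigma_I\beta_I+\nu(T_I)\big)
+C\eps_k(x)\sum_{j\ge k}2^{k-j}(\sigma_j^2*p_k)(x)^{1/2}.
\]
We have $\int L^{-2}dx\le C2^k$, and the sum of $2^{k/2}|I|^{1/2}$ over $2^{-k}\ge|I|$ is bounded. So after integration in $x$ and summation in $k$ the right side is at most
\[
C\sum_I\big(|I|\sigma_I\beta_I+\nu(T_I)\big)+C\sum_k\sum_{j\ge k}2^{k-j}\|\eps_k\|_{L^2(K)}\|\sigma_j\|_2<\infty .
\]
Thus $Y_k$ is summable.

\emph{Step 3: freezing the coefficients.} For $x+t\in J$ we have
\[
\phi(\Gamma(x+t))=\frac{h^{1/2}\Delta_t\Gamma(x)}{(h-H(x,x+t))^2},\qquad|h-H(x,x+t)|\asymp h+|t| .
\]
By the Cauchy--Schwarz inequality, replacing $g_k(s)$ by $g_k(x)$ in $\int_Jg_k\,\phi\circ\Gamma\,ds$ causes an error at most $C\eps_k(x)\alpha_k(x)$. Replacing next $H(x,x+t)$ by $i\tau_kt$ causes an error at most
\[
C\int\frac{h^{1/2}|\Delta_t\Gamma(x)|\,|H(x,x+t)-i\tau_kt|}{(h+|t|)^3}\,dt\le C\eps_k(x)^2 .
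\]
Extending the integral from $J$ to $\R$ costs $O(2^{-k/2})$. All three errors are summable. What remains is
\[
g_k(x)h^{1/2}\int_\R\frac{\Delta_t\Gamma(x)\,dt}{(h-i\tau_kt)^2}=-\frac{g_k(x)}{\tau_k^2}\,h^{1/2}\,\mathcal D\Gamma(x+ih/\tau_k),
\]
which proves \eqref{key}.
\end{proof}

\section{Besov decompositions and radial limits}

In this section we prove Theorem \ref{fatou}. We write $\lambda=x+iy$, and $dA$ is area measure.

\begin{proof}[Proof of Theorem \ref{fatou}\,{\rm(b)}]
Let $\gamma$ satisfy \eqref{T} and \eqref{B}. For almost all $x,s$ in its domain,
\[
|\gamma(s)-\gamma(x)|^2\le4|a(s)-a(x)|^2+C|u(s)-u(x)|\,|s-x|^{1/2}.
\]
So \eqref{en} holds. Let $(\Gamma,K)$ be any of the curves given by Lemma \ref{ext}. We must show that $W\Gamma<\infty$ a.e.\ on $K$. In general,
\begin{equation}\label{Wv}
Wv(x)\le C\int_\R\frac{|\Delta_tv(x)|}{|t|^{3/2}}\,dt .
\end{equation}
Thus $Wu<\infty$ a.e., while $Wa=0$. It remains to consider $v=\Gamma-a-u$, which vanishes a.e.\ on $K$.

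Let $K_1\subset K$ be compact, of nearly full measure, and such that $|K\cap[x-r,x+r]|\ge cr$ for $x\in K_1$, $r\le\pi$. Let $\delta(s)=\dist(s,K_1+2\pi\mathbb Z)$. Average $|v(s)-v(s')|$ over those $s'\in K+2\pi\mathbb Z$ with $|s'-s|\le2\delta(s)$. Where $\delta(s)>0$, this gives
\[
\frac{|v(s)|}{\delta(s)^{1/2}}\le C\Big(\int\frac{|\Delta_t(\Gamma-a)(s)|^2}{t^2}\,dt\Big)^{1/2}+C\int\frac{|\Delta_tu(s)|}{|t|^{3/2}}\,dt .
\]
The right side is integrable over a period. By \eqref{Wv} and Fubini's theorem, $\int_{K_1}Wv\,dx$ is at most a constant times this integral.
\end{proof}

From now on $(\Gamma,K)$ is a Dirichlet curve with $W\Gamma<\infty$ a.e.\ on $K$. Write $\Gamma=a+\bar b$, where $a,b\in\Lambda^{2,2}_{1/2}$ are regarded as periodic holomorphic functions in the upper half-plane. Then
\[
2\pi|b'(\lambda)|=|\mathcal D\Gamma(\lambda)|\le Cy^{-1/2};
\]
in particular $b$ is continuous up to the boundary. Choose compact sets $K_2\subset K_1\subset K$, with $|K\setminus K_2|$ as small as we please, such that $W\Gamma$ is bounded on $K_1$, $\eps_k\to0$ uniformly on $K_1$, and $|K_1\cap[x-r,x+r]|/(2r)\to1$ uniformly for $x\in K_2$. It suffices to prove (a) with $K_2$ in place of $K$. Put
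\[
\delta(x)=\dist(x,K_2),\qquad\Omega=\{x+iy:0<y\le1,\ y\ge\delta(x)\}.
\]

\begin{lem}\label{saw}
We have $\int_\Omega|b'|\,y^{-1/2}dA<\infty$, and $\Gamma|_{K_2}$ is a Besov arc.
\end{lem}

\begin{proof}
Let $G=|b'|y^{-1/2}\le C/y$, and let $D_\lambda$ be the disc with center $\lambda$ and radius $y/2$. If $y_0$ is small, $\lambda\in\Omega$ and $y\le y_0$, then at least half of the area of $D_\lambda$ lies above $K_1$. Divide $D_\lambda$ into two sets of equal area, one of them above $K_1$. The subharmonicity of $\log|b'|$ and Jensen's inequality on the two sets give
\[
G(\lambda)\le C\Big(y^{-2}\int_{D_\lambda}G\,1_{K_1\times\R}\,dA\Big)^{1/2}\Big(y^{-2}\int_{D_\lambda}G\,dA\Big)^{1/2}.
\]
Let $S_\eta$ be the integral of $G$ over $\Omega_\eta=\Omega\cap\{\eta\le y\le y_0\}$. The discs with centers in $\Omega_\eta$ lie in the bounded set $\Omega'=\{\max(\delta(x),\eta)/3\le y\le2y_0\}$. On each vertical line, $\int dy/y$ over $\Omega'\setminus\Omega_\eta$ is at most $\log6$. So $\int_{\Omega'}G\,dA\le S_\eta+C$. By the Cauchy--Schwarz inequality and Fubini's theorem,
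\[
S_\eta\le C\Big(\int_{K_1}W\Gamma\,dx\Big)^{1/2}(S_\eta+C)^{1/2}.
\]
Hence $S_\eta$ is bounded as $\eta\to0$, which proves the first assertion.

Let $\tilde\delta(x)=\dist(x,K_2+2\pi\mathbb Z)$, $v(x+iy)=\overline{b(x+i\max(y,\tilde\delta(x)))}$ and $u=v|_\R$. Then $\Gamma=a+u$ on $K_2$. For $y<\tilde\delta(x)$ we have $|\nabla v|\le C\tilde\delta(x)^{-1/2}$. Together with the first assertion, this shows that $m(y)=\|\nabla v(\cdot+iy)\|_1$ satisfies $\int_0^1m(y)y^{-1/2}dy<\infty$. Since $\|\Delta_tu\|_1\le2\int_0^tm(y)\,dy+tm(t)$, we get $u\in\Lip^{1,1}_{1/2}$.
\end{proof}

For the radial limits we follow the idea of Nagel and Rudin \cite{NR} of restricting $f$ to an almost analytic disc. Here one of the errors is only square integrable, and the next lemma absorbs it.

\begin{lem}\label{dbar}
Let $g$ be bounded and locally Lipschitz in the upper half-plane, with bounded support. Suppose that, almost everywhere,
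\[
|\nabla g|\le C/y,\qquad|\bar\partial g|\le\eps|\partial g|+e,
\]
where the nonnegative functions $\eps$ and $e$ satisfy $\int(\eps^2/y+e)\,dA<\infty$. Then $\lim_{y\to0}g(x+iy)$ exists for a.e.\ $x$.
\end{lem}

\begin{proof}
The function $|\partial g|^2-|\bar\partial g|^2$ is the Jacobian of $g$. Stokes' formula and the relation $g_x=2\bar\partial g-ig_y$ give, for $\eta>0$,
\[
\int_{y>\eta}(y-\eta)(|\partial g|^2-|\bar\partial g|^2)\,dA
=\int_{y>\eta}\Im(\bar g\,\bar\partial g)\,dA+\frac14\int|g(x+i\eta)|^2dx .
\]
Since $|\nabla g|\le C/y$, the finite quantity $S=\int_{y>\eta}y|\partial g|^2dA$ satisfies
\[
S\le C+C\int_{y>\eta}|\bar\partial g|\,dA\le C+CS^{1/2}.
\]
So $S$ is bounded independently of $\eta$, and $\bar\partial g\in L^1$.

Apply the Cauchy--Pompeiu formula to $g(\cdot+i\eta)$ at $\lambda$ and at $\bar\lambda$, subtract, and let $\eta\to0$ along a sequence for which the boundary values converge weak-$*$. We find that $g(\lambda)$ differs from the Poisson integral of a bounded function by at most
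\[
C\int\frac{y\,|\bar\partial g(w)|}{|w-\lambda|\,|w-\bar\lambda|}\,dA(w)
\le C\theta+\frac C\theta\int\frac{y\,|\bar\partial g(w)|}{(y+|w-x|)^2}\,dA(w),\qquad0<\theta<\frac12 .
\]
The term $C\theta$ accounts for $|w-\lambda|<\theta y$. The finite measure $|\bar\partial g|\,dA$ gives no mass to $\R$. So for a.e.\ $x$ its mass in $\{|w-x|<r\}$ is $o(r)$, and the last integral tends to $0$ with $y$. Let $\theta\to0$ and use Fatou's theorem for the Poisson integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fatou}\,{\rm(a)}]
By Lemma \ref{saw}, only the radial limits remain. Define
\[
\Phi(\lambda)=a(x+iy)+3\,\overline{b(x+iy)}-2\,\overline{b(x+2iy)}=\int_\R\Gamma(x+yt)\,\kappa(t)\,dt,
\]
where
\[
\kappa(t)=\frac1{2\pi i}\Big(\frac1{t-i}-\frac3{t+i}+\frac2{t+2i}\Big)=\frac{3i}{\pi(1+t^2)(t+2i)} .
\]
By Lemma \ref{saw}, $|\bar\partial\Phi|\,y^{-1/2}$ is integrable over $\Omega$. We have $\int\kappa=1$ and $\int t\kappa(t)\,dt=i$, so this extension sends the functions $1$ and $s$ to $1$ and $\lambda$.

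Suppose that $2^{-k-1}<y\le2^{-k}$, $x_0\in K_1$ and $|x-x_0|\le2y$. Put $\zeta=\Gamma(x_0)$ and $\tau=\tau_k(x_0)$. The kernel $y^{-1}\kappa((s-x)/y)$, and $y$ times its gradient in $\lambda$, are bounded by $Cy^2(y+|s-x_0|)^{-3}$. The definition of $\eps_k$ therefore gives
\begin{gather}
|\Phi-\zeta|+y|\nabla\Phi|\le C\eps_k(x_0)\,y^{1/2},\label{P1}\\
|\ip\Phi\zeta-1-i\tau(\lambda-x_0)|+y|\ip{\partial\Phi}\zeta-i\tau|+y|\ip{\bar\partial\Phi}\zeta|\le C\eps_k(x_0)\,y .\label{P2}
\end{gather}
In particular, uniformly as $y\to0$,
\[
1-|\Phi|^2=2\Re(1-\ip\Phi\zeta)-|\Phi-\zeta|^2=2\tau y+o(y).
\]
Fix $y_0$ so small that on $\Omega_0=\Omega\cap\{y\le y_0\}$ we have $1-|\Phi|^2\asymp y$, $|\ip{\partial\Phi}\zeta|\asymp1$ and $|K_1\cap[x-2y,x+2y]|\ge y$. For $\lambda\in\Omega_0$ we can then choose $x_0$ so that
\[
\eps_k(x_0)^2\le\eps(\lambda)^2:=\frac1y\int_{K_1\cap[x-2y,x+2y]}\eps_k^2\,ds .
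\]
By Lemma \ref{dor}, $\eps^2/y$ is integrable over $\Omega_0$.

Let $f\in H^\infty(\bn)$. The Schwarz lemma shows that
\begin{equation}\label{sch}
|f'(z)v|\le C\Big(\frac{|\ip v\zeta|}y+\frac{|v|}{y^{1/2}}\Big)
\quad\text{if }1-|z|\ge cy,\ |z-\zeta|\le Cy^{1/2}.
\end{equation}
Hence $g=f\circ\Phi$ satisfies $|\nabla g|\le C/y$ on $\Omega_0$. Let $\theta=\ip{\bar\partial\Phi}\zeta/\ip{\partial\Phi}\zeta$. Then $|\theta|\le C\eps(\lambda)$, and $v=\bar\partial\Phi-\theta\,\partial\Phi$ is orthogonal to $\zeta$. Since $\bar\partial g-\theta\,\partial g=f'(\Phi)v$, we get from \eqref{sch} and \eqref{P1}
\[
|\bar\partial g|\le C\eps|\partial g|+C|\bar\partial\Phi|\,y^{-1/2}+C\eps^2/y\quad\text{on }\Omega_0 .
\]

Let $\chi$ be a smooth function equal to $1$ on $[0,y_0/3]$ and to $0$ on $[y_0/2,\infty)$. Put $\tilde g(x+iy)=\chi(y^*)g(x+iy^*)$, where $y^*=\max(y,\delta(x))$. On the set $\{y<\delta(x)<y_0\}$ we have $|\nabla\tilde g|\le C/\delta(x)$, which is integrable there. So Lemma \ref{dbar} applies to $\tilde g$, and $f(\Phi(x+iy))$ converges as $y\to0$ for a.e.\ $x\in K_2$.

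For such $x$ take $x_0=x$ and put $r(y)=\Re\ip{\Phi(x+iy)}\zeta$. By \eqref{P1} and \eqref{P2}, $1-r(y)\asymp y$, and $v=\Phi(x+iy)-r(y)\zeta$ satisfies $|v|=o(y^{1/2})$ and $\ip v\zeta=o(y)$. Applying \eqref{sch} on the segment between the two points gives $f(\Phi(x+iy))-f(r(y)\zeta)\to0$. Since $r(y)$ is continuous and tends to $1$, $f$ has a radial limit at $\zeta$.
\end{proof}

\section{Curves of low regularity}

\begin{proof}[Proof of Corollary \ref{young}]
We may assume $p\ge1$. Let $v(t)$ be the $p$-th power of the $p$-variation of $\gamma$ on $[0,t]$. It is continuous and increasing, and $|\gamma(t)-\gamma(s)|^p\le v(t)-v(s)$ for $s<t$. By Young's inequality \cite{Yo}, the integral exists and
\begin{equation}\label{YL}
\Big|\int_s^t\ip{d\gamma}\gamma-\big(\ip{\gamma(t)}{\gamma(s)}-1\big)\Big|\le C(v(t)-v(s))^{2/p}.
\end{equation}
Since $\Re\ip{\gamma(t)}{\gamma(s)}-1=-\frac12|\gamma(t)-\gamma(s)|^2$ and $2/p>1$, we have $\int_0^t\ip{d\gamma}\gamma=i\vartheta(t)$ with $\vartheta$ real and continuous.

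If $\vartheta\equiv0$, then \eqref{YL} shows that the curve has zero length, so it is a peak set. Otherwise, after restricting and possibly reversing the parameter, $\vartheta$ takes a value $x_1\in(0,1]$. For $0\le x\le x_1$ let $t(x)$ be the first time at which $\vartheta=x$. The increasing function $v(t(x))$ is differentiable a.e., so it is Lipschitz on some compact set $K$ of positive measure. There $\tilde\gamma(x)=\gamma(t(x))$ satisfies
\[
|\tilde\gamma(s)-\tilde\gamma(x)|\le C|s-x|^{1/p},\qquad
\ip{\tilde\gamma(s)}{\tilde\gamma(x)}=1+i(s-x)+O(|s-x|^{2/p}).
\]
On a small piece of $K$ this gives \eqref{T}. Moreover $\tilde\gamma$ extends to a periodic function which is H\"older continuous of order $1/p>1/2$, and hence is in $\Lip^{1,1}_{1/2}$. So the curve contains a Besov arc and is not a peak set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lac}]
Since the series is lacunary and $c_k\to0$, we have $\Delta_t\varphi=o(|t|^{1/2})$ uniformly. Since $\sum c_k^2<\infty$, $\varphi\in\Lip^{2,2}_{1/2}$. The formula
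\[
\ip{\gamma(s)}{\gamma(x)}=e^{i(s-x)}\cos(\varphi(s)-\varphi(x))
\]
gives the stated expansion, and shows that $(\gamma,K)$ is a Dirichlet curve for every short closed interval $K$. Also $\Delta_t\gamma(x)=\Delta_t\varphi(x)\,v(x)+O(\min(|t|,1))$ with a unit vector $v(x)$. So $|\mathcal D\gamma|=|\mathcal D\varphi|+O(\log(2/y))$, and $W\gamma(x)<\infty$ if and only if $W\varphi(x)<\infty$.

We have $|\mathcal D\varphi(\lambda)|=\pi|\sum c_kn^{k/2}e^{in^k\lambda}|$. Thus $W\varphi\le C\sum|c_k|$. For $n^{-k}\le y\le2n^{-k}$,
\[
y^{1/2}|\mathcal D\varphi(x+iy)|\ge c|c_k|-C\sum_{j\ne k}n^{-|j-k|/2}|c_j|,
\]
with absolute constants. Integrate against $dy/y$ and sum over $k\le m$. For large $n$ we obtain $W\varphi(x)\ge c\sum_{k\le m}|c_k|-C\sup|c_j|$.

If $\sum|c_k|<\infty$, the curve contains a Besov arc by Theorem \ref{fatou}(a). Suppose that $\sum|c_k|=\infty$, so that $W\gamma\equiv\infty$. If a representing measure $\rho$ charged the curve, then, since $\rho\ll\ell$, we would have $\ell\ll\rho$ on $\gamma(K)$ for some compact $K$ of small diameter and positive measure. As $V\rho=0$, this contradicts Theorem \ref{comp}. By Theorem \ref{A}, the curve is a peak set.
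\end{proof}

\section{Polynomial hulls and traces of commutators}

For a measure $\mu$ on $\sn$ let $\mathcal H$ be the closure of the polynomials in $L^2(\mu)$, and let $Z_j$ be multiplication by $z_j$ on $\mathcal H$. Each commutator $[Z_j^*,Z_j]$ is positive, and
\[
D:=\sum_j[Z_j^*,Z_j]=I-\sum_jZ_jZ_j^* .
\]
Estimating commutators through fine partitions of the spectrum is an idea used by Voiculescu \cite{Vo}. On the sphere it gives the following bound.

\begin{lem}\label{trace}
If $\mu$ is carried by $X$, then $\tr D\le2\ell(X)$.
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\mathcal H$, and extend $D$ by zero on $\mathcal H^\perp$. Since $\mathcal H^\perp$ is invariant under $\bar z_j$, we have $Z_j^*\Pi e=\Pi(\bar z_je)$. If $e\in L^2(\mu)$ is a unit vector supported in $Q(\zeta,r)$, then
\[
\Big(\sum_j\|\Pi(\bar z_je)\|^2\Big)^{1/2}\ge\|\Pi(\ip\zeta z\,e)\|\ge\|\Pi e\|-r .
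\]
Hence $\ip{De}e=\|\Pi e\|^2-\sum_j\|\Pi(\bar z_je)\|^2\le2r$.

Take a sequence of coverings of $X$ by balls $Q(\zeta_i,r_i)$ with $\sup r_i\to0$ and $\sum r_i\to\ell(X)$, and refine each to a partition. Let $E_n$ be the conditional expectation in $L^2(\mu)$ with respect to the $n$-th partition. Then $\|E_nD^{1/2}\|_{HS}^2=\tr E_nDE_n\le2\sum r_i$. Since $E_n\to I$ strongly, Fatou's lemma finishes the proof.
\end{proof}

The next lemma belongs to the theory of the principal function; we include a proof. We use the theorem of Helton and Howe \cite{HH}: if $[T^*,T]$ is of trace class, there is a compactly supported real measure $\omega$ on $\mathbb C$ such that
\[
\tr[p(T,T^*),q(T,T^*)]=\int(\bar\partial p\,\partial q-\partial p\,\bar\partial q)\,d\omega
\]
for all polynomials $p,q$ in $z,\bar z$, whatever the order of the factors.

\begin{lem}\label{mult}
Let $[T^*,T]$ be positive and of trace class, and let $T$ have at most countably many eigenvalues. Then
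\[
\int_{\mathbb C}\dim\ker(T-w)^*\,dA(w)\le\pi\tr[T^*,T].
\]
\end{lem}

\begin{proof}
Put $T_w=T-w$. Taking $p=\bar z-\bar w$ and $q=(z-w)|z-w|^{2n-2}$ gives
\[
\tr\big(F(T_w^*T_w)-F(T_wT_w^*)\big)=\int F'(|z-w|^2)\,d\omega(z)
\]
for $F(t)=t^n$, and hence for all polynomials $F$. In particular $\omega(\mathbb C)=\tr[T^*,T]$. The formula extends to $F(t)=-\eps/(\eps+t)$: expand $F$ in powers of $(R-t)/(R+\eps)$ with $R$ large, and note that the resulting series of differences converges in trace norm. Thus
\[
\tr\big(\eps(\eps+T_wT_w^*)^{-1}-\eps(\eps+T_w^*T_w)^{-1}\big)=\int\frac{\eps\,d\omega(z)}{(\eps+|z-w|^2)^2}.
\]
The integral of the right side in $w$ is $\pi\omega(\mathbb C)$. The operator on the left is positive. If $w$ is not an eigenvalue of $T$, it converges strongly, as $\eps\to0$, to the projection onto $\ker T_w^*$. Apply Fatou's lemma to the trace and then to the integral.
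\end{proof}

\begin{proof}[Proof of Theorem \ref{hull}]
Every point of $\sn$ is a peak point for the polynomials, so $Y=\widehat X\setminus X$ equals $\widehat X\cap\bn$. Assume $Y\ne\emptyset$ and take $\mu=\ell|_X$. For $a\in\bn$ define
\[
R(a):\mathcal H^N\to\mathcal H,\qquad R(a)(f_1,\dots,f_N)=\sum_j(z_j-a_j)f_j .
\]
We have
\[
R(a)R(a)^*=\sum_j(Z_j-a_j)^*(Z_j-a_j)-D\ge(1-|a|)^2I-D,
\]
and $D$ is compact by Lemma \ref{trace}. So the range of $R(a)$ is closed and has finite codimension.

We claim that $a\in Y$ if and only if $R(a)$ is not onto. If $a\in Y$, there is a probability measure $\rho$ on $X$ with $\int f\,d\rho=f(a)$ for all polynomials, and hence for all $f\in A(\bn)$. Taking the real part of $f(z)=(r+1-\ip z\zeta)^{-1}$ gives $\rho(Q(\zeta,r))\le4r/(1-|a|)$. Therefore $\rho\le4\mu/(1-|a|)$. So evaluation at $a$ is a bounded functional on $\mathcal H$, represented by a vector $k_a\ne0$, and $Z_j^*k_a=\bar a_jk_a$ for all $j$. Thus $R(a)$ is not onto. Conversely, let $k\ne0$ be orthogonal to the range of $R(a)$. Then $\ip pk=p(a)\ip1k$ for polynomials $p$, so $\ip1k\ne0$ and $|p(a)|\le C\max_X|p|$. Applying this to the powers of $p$ gives $a\in\widehat X$.

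Next fix $a_0\in Y$. Let $L$ be the orthogonal complement of the range of $R(a_0)$, and let $m=\dim L$. Define $S(a):\mathcal H^N\oplus L\to\mathcal H$ by $S(a)(f,l)=R(a)f+l$, and let $G$ be a bounded right inverse of $S(a_0)$. For $a$ near $a_0$ the operator $S(a)$ is onto, and
\[
I-G(S(a)G)^{-1}S(a)
\]
is a projection onto $\ker S(a)$ which depends holomorphically on $a$. Let $M(a)$ be its component in $L$. Then $R(a)$ is onto if and only if $M(a)$ is onto $L$. So, near $a_0$, the set $Y$ is the common zero set of the holomorphic functions $\det(M(a)v_1,\dots,M(a)v_m)$, where $v_i\in\mathcal H^N\oplus L$. Being closed in $\bn$, $Y$ is an analytic subset of $\bn$. It has no isolated points, by the Shilov idempotent theorem.

The vectors $k_a$, $a\in Y$, are linearly independent. So the number $n_j(w)$ of points of $Y$ with $z_j=w$ is at most $\dim\ker(Z_j-w)^*$. An eigenvalue $w$ of $Z_j$ satisfies $\mu\{z_j=w\}>0$, so there are at most countably many. By Lemmas \ref{mult} and \ref{trace},
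\[
\sum_j\int_{\mathbb C}n_j(w)\,dA(w)\le\pi\tr D\le2\pi\ell(X).
\]
A component of dimension at least two would make some $n_j$ infinite on an open set. Hence $Y$ has pure dimension one, and by Wirtinger's formula the left side is its area.
\end{proof}

\section{Remarks}

We do not describe the peak sets whose length is not $\sigma$-finite, and Theorem \ref{main} is false without its hypothesis on the length. Surface measure is a Henkin measure which gives no mass to any Besov arc. In the other direction, there are peak sets of Euclidean dimension $2N-1$ \cite{St}. By Frostman's lemma, such a set carries a measure $\mu\ne0$ with $\mu(Q(\zeta,r))\le Cr^{s}$ for some $s>1$. Since $P\mu(\zeta)+V\mu(\zeta)\le C\int d(\zeta,\eta)^{-1}d\mu(\eta)$, this measure satisfies $(\mathcal C)$ but not $(H)$.

In Theorem \ref{hull}, finite length cannot be replaced by $\sigma$-finite length. Let $X$ be the intersection of $\sn$ with a convergent sequence of distinct complex lines through the origin, together with their limit. Then $\widehat X$ contains infinitely many discs through $0$, so $\widehat X\setminus X$ is not an analytic curve.

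\end{document}
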